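\documentclass[oneside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\Z}{\mathbf Z}
\newcommand{\sub}{\subseteq}
\newcommand{\ez}{\varepsilon_0}
\newcommand{\mm}{\mathfrak m}

\begin{document}

\title[Elementary classes in $F$]{The Elementary Classes of the Subgroups\\ of R.~Thompson's group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper finds all the ordinals that occur as elementary classes of subgroups of Thompson's group $F$. The class of an elementary amenable group counts the extensions and direct limits needed to assemble it from finite and abelian groups. Brin \cite{BrinEA} realized every non-limit ordinal up to $\omega^2+1$ inside $F$ and asked whether one can go higher. Bleak, Brin and Moore \cite{BBM} found subgroups whose classes are cofinal in $\ez$, the least solution of $\omega^x=x$. We prove the matching upper bound, and the list of classes ends at $\ez+1$.

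\subsection{Background}

Let $PL_o(I)$ be the group of increasing piecewise linear homeomorphisms of $I=[0,1]$. The group $F$ consists of those with dyadic breakpoints and with slopes that are powers of $2$. It is not elementary amenable. See \cite{CFP}.

The closest earlier work is \cite{BBM}. It shows that for each $\alpha<\ez$ there is a finitely generated elementary amenable subgroup of $F$ of class $\alpha+2$. Its authors also conjectured that every finitely generated subgroup of $PL_o(I)$ with no copy of $F$ embeds in one of their examples, and they noted that this would make $\ez$ a strict upper bound for the classes of the finitely generated ones. We prove that bound for $F$ directly, with no embedding theorem.

\subsection{The classes $EG_\alpha$}

We follow \cite{Chou,BrinEA}. The finite groups and the abelian groups form $EG_0$. Extensions and direct limits of groups in $EG_\alpha$ form $EG_{\alpha+1}$, and one takes unions at limit ordinals. The \emph{elementary class}, or \emph{class}, of a group is the least $\alpha$ for which it lies in $EG_\alpha$. A group has a class exactly when it is elementary amenable, and passing to a subgroup or a quotient does not raise the class \cite{Chou}. No class is a limit ordinal.

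\subsection{Results and questions}

\begin{thm}\label{Main}
An ordinal $\alpha$ is the elementary class of a subgroup of $F$ if and only if $\alpha\le\ez+1$ and $\alpha$ is not a limit ordinal. It is the class of a finitely generated subgroup of $F$ if and only if $\alpha<\ez$ and $\alpha$ is neither a limit ordinal nor the successor of one.
\end{thm}

The existence statements follow quickly from \cite{BBM}. The new content is the next theorem.

\begin{thm}\label{Bound}
Every finitely generated elementary amenable subgroup of $F$ has class less than $\ez$.
\end{thm}

In particular, no finitely generated elementary amenable subgroup of $F$ contains copies of all the elementary amenable groups of \cite{BBM}. Our proof uses the dyadic structure of $F$, and it leaves open the following revision of \cite[Question 2]{BrinEA}.

\begin{question}
Does $PL_o(I)$ have an elementary amenable subgroup of class greater than $\ez+1$?
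\end{question}

\subsection{Section contents}

Section \ref{TopSec} singles out certain intervals, called tops, whose stabilizers are nested. Section \ref{GraphSec} shows that tops fall into finitely many orbits and have tree-like Schreier graphs. Section \ref{ArraySec} turns class at least $\ez$ into arbitrarily large triangular arrays of tops. Section \ref{LadderSec} shows that large arrays are densely accompanied by special tops, called ladders. Section \ref{CountSec} forms a graph from the limiting patterns of ladders and reaches a contradiction by counting its components in a tower of cyclic covers. Section \ref{MainSec} concludes.

\section{Focal orbitals and tops}\label{TopSec}

\subsection{Conventions and quoted results}

Until Section \ref{MainSec}, $G$ is a fixed finitely generated elementary amenable subgroup of $F$. Functions act on the right. An \emph{orbital} of a subgroup is a component of the set of points that it moves. We quote three results.

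\begin{enumerate}
\item[(U)] \cite[Theorem 1]{BrinU} If $O$ is an orbital of $H\le PL_o(I)$, and the restriction to $O$ of some element of $H$ is the identity near exactly one end of $O$, then $H$ contains a copy of $F$. So this never happens for $H\le G$.
\item[(W)] \cite{WW} A countable elementary amenable group has no infinite sequence of non-trivial finitely generated subgroups $K_n$ in which $K_{n+1}$ lies in $[K_n,K_n]$ and in every normal subgroup of $K_n$ of index at most $n+1$.
\item[(T)] \cite{DNR}, \cite[Section 4]{Navas} A finitely generated group of increasing homeomorphisms of an open interval with no global fixed point has a minimal non-empty closed invariant set $\Lambda$. Either $\Lambda$ is a discrete orbit, or it is perfect and lies in every non-empty closed invariant set. In the second case, the minimal action obtained by collapsing the gaps of $\Lambda$ either commutes with a fixed point free homeomorphism or can carry any compact interval into any open interval.
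\end{enumerate}

Let $O$ be an orbital of a finitely generated $H\le G$. Write $G_O$ for its stabilizer in $G$. The base $2$ logarithm of the slope at the left end is a non-zero homomorphism $\phi_O:G_O\to\Z$. Let $K_O$ be its kernel. By (U), the elements of $K_O$ are compactly supported as homeomorphisms of $O$.

Suppose that the minimal set $\Lambda$ of $H$ in $O$ is perfect. A cyclic group has no perfect minimal set, so $H\cap K_O$ acts non-trivially on $\Lambda$. This excludes the first alternative at the end of (T). Therefore:
\begin{equation}\label{Expand}
\text{if an open interval meets $\Lambda$, each compact subset of $O$ lies in a translate of it.}
\end{equation}
We then call $O$ \emph{focal}, and say it is \emph{focal for} every $H'$ with $H\le H'\le G_O$. The closure $\Lambda(H',O)$ of $\Lambda H'$ in $O$ lies in every non-empty closed $H'$-invariant subset of $O$, and it satisfies \eqref{Expand} for $H'$. Put $\Lambda_O=\Lambda(G_O,O)$.

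\begin{lemma}\label{Hole}
Let $O$ be focal for $H$. If $h\in H$ is the identity on an open interval that meets $\Lambda(H,O)$, then $h\in K_O$.
\end{lemma}

\begin{proof}
Otherwise $h$ has an orbital $(a,x)$ with $a=\inf O$ and $x\in O$. By \eqref{Expand}, a conjugate $h'$ of $h$ is the identity near $x$. Then $(a,x)$ is an orbital of $\langle h,h'\rangle$, and $h'$ contradicts (U).
\end{proof}

\subsection{Tops}

For focal orbitals write $A\preceq P$ if $G_A\le G_P$ and $\Lambda_A\sub\Lambda_P$. This is a partial order, and it implies $A\sub P$. Lemma \ref{Hole} gives $K_A\le K_P$, so $\phi_P$ restricts to a rational multiple of $\phi_A$.

\begin{defn}
A focal orbital $A$ is a \emph{top} if $G_A\le K_P$ whenever $A\prec P$.
\end{defn}

If $A$ is a top and $A\prec P$, then $P$ contains the closure of $A$.

\begin{lemma}\label{Enlarge}
Let $\mathcal A$ be a finite non-empty set of focal orbitals whose intersection $V$ meets $\Lambda_A$ for each $A\in\mathcal A$. Let each of $h_1,\dots,h_n\in G$ satisfy $Ah_i\cap A\ne\emptyset$ for some $A\in\mathcal A$. Then there is a focal $P$, preserved by the $h_i$, such that $A\preceq P$ for all $A\in\mathcal A$ and $\phi_P$ is non-zero on some $h_i$ or some $G_A$.
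\end{lemma}

\begin{proof}
Let $t_A$ generate $G_A$ modulo $K_A$. Take a finitely generated $E_A\le G_A$ containing $t_A$, large enough that $A$ is focal for $E_A$ and $V$ meets $\Lambda(E_A,A)$. Let $H$ be generated by the $E_A$ and the $h_i$. Let $P$ be its orbital containing $\bigcup\mathcal A$, with minimal set $\Lambda$.

If $\bigcup\mathcal A$ were in a gap of $\Lambda$, all the generators would preserve that gap. So $\Lambda$ meets some $A$ and contains $\Lambda(E_A,A)$. It then meets $V$, and so contains $\Lambda(E_A,A)$ for every $A$. Thus $P$ is focal for $H$. Lemma \ref{Hole} gives $E_A\cap K_A\le K_P$, so $\phi_P$ is non-zero on some $t_A$ or $h_i$. The ends of $P$ are therefore ends of orbitals of these finitely many elements. Hence $P$ is eventually constant as the $E_A$ increase. For that $P$ we have $G_A\le G_P$. Since $\Lambda_P$ meets $A$, it contains $\Lambda_A$.
\end{proof}

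\begin{prop}\label{Tops}
\leavevmode
\begin{enumerate}
\item[(a)] For each focal $O$ there is a top $A\succeq O$ such that $\phi_A$ restricts to a non-zero multiple of $\phi_O$.
\item[(b)] Two tops are comparable if their intersection meets both of their minimal sets. In particular, the tops above a given top form a chain.
\item[(c)] Let $A$ be a top, and let $H\not\le K_A$ be generated by finitely many elements $h$ with $Ah\cap A\ne\emptyset$. There is a unique top $P\succeq A$ with $H\le G_P$ and $H\not\le K_P$.
\item[(d)] If $A$ is a top, every element of $G$ that is the identity on an open interval meeting $\Lambda_A$ lies in $K_A$. Also $G_A$ is the stabilizer of $\inf A$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Only finitely many $A\succeq O$ have $\phi_A(G_O)\neq0$, because their ends are ends of orbitals of $t_O$. A maximal one is a top.

(b) Apply Lemma \ref{Enlarge} to the two tops. The resulting $P$ equals one of them.

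(c) Apply Lemma \ref{Enlarge} and then (a). If $\phi_P(G_A)\ne0$, then $P=A$. Uniqueness follows from (b).

(d) The first claim follows from (c) and Lemma \ref{Hole}. If $g$ fixes $\inf A$, then the first claim puts a non-zero power of $g$ in $G_A$. So the top that (c) assigns to $g$, if there is one, is $A$.
\end{proof}

We call $P$ in (c) the top \emph{of $H$} above $A$.

\subsection{Levels}

Each top $P$ has two \emph{levels}, $P^+$ and $P^-$, with groups $K(P^+)=G_P$ and $K(P^-)=K_P$. We think of levels as times. The level $P^+$ is earlier than $P^-$, and both are earlier than the levels of any $Q\prec P$. Later levels have smaller groups. A top $B$ is \emph{ahead of} $\lambda$ if $B^+$ is equal to or later than $\lambda$.

Fix a finite symmetric generating set of $G$. Let $\Gamma(\lambda)$ be the Schreier graph on the cosets $K(\lambda)z$. We name a vertex by any of its representatives. The graph at a later level covers the graph at an earlier one. Left multiplication by $h$ carries $\Gamma(P^\pm)$ to $\Gamma((Ph^{-1})^\pm)$, and we call this \emph{translation}. In particular $G_P/K_P\cong\Z$ is the deck group of $\Gamma(P^-)\to\Gamma(P^+)$.

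\section{The geometry of the levels}\label{GraphSec}

\subsection{Heights}

A \emph{dyadic interval of depth $m$} is an interval $[j2^{-m},(j+1)2^{-m}]$. Choose $D$ so that each generator maps each dyadic interval of depth $D$ affinely onto a dyadic interval of depth at most $2D$.

Let $A$ be a top with left end $a$. By Proposition \ref{Tops}(d), the vertices of $\Gamma(A^-)$ are the right-hand germs at $a$ of the elements of $G$. The \emph{height} $e(z)$ is $-\log_2$ of the slope of the germ $z$. It changes by at most $D$ along an edge. The right end of $A$ gives a second height, for which the next lemma also holds.

\begin{lemma}\label{Height}
There are constants $\Delta$ and $\delta(m)$, independent of $A$, for which the following hold in $\Gamma(A^-)$.
\begin{enumerate}
\item[(a)] If $e\ge e(z)-m$ on a path starting at $z$, then its label maps the dyadic interval of depth $m+D$ that contains a right neighborhood of $az$ affinely onto a dyadic interval.
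\item[(b)] If $e\ge\max(e(z),e(z'))-m$ on a path from $z$ to $z'$, then $d(z,z')\le\delta(m)$.
\item[(c)] From any vertex $z$ of a geodesic, in at least one direction, the geodesic has $e>e(z)-\Delta$ throughout.
\item[(d)] Every vertex of a geodesic is within $\Delta$ of every path with the same ends.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the successive images of the interval have depth at least $D$. In (b), the label carries a dyadic interval of depth $m+D$ affinely onto one of depth at most $2m+D$. There are finitely many such pairs of intervals, and a shortest word that does the same job also labels a path from $z$ to $z'$.

Put $m=(\delta(D)+1)D$. Suppose that a geodesic falls to height $e(z)-m$ or less on both sides of $z$. By (b), the first vertices at which it does so are within $\delta(D)$ of each other. But each is farther than that from $z$. This proves (c).

For (d), let $p$ be a path between the ends $x$ and $y$, named so that $e>e(z)-m$ between $z$ and $x$. If $p$ has a vertex of height at most $e(z)+m$, then the first one is within $\delta(2m)$ of $z$. If not, move along the geodesic from $x$ and from $y$ toward $z$ until the height is at most $e(z)+m$. Applying (b) to the path through $p$ puts the two vertices reached within $\delta(D)$ of each other. Again each is farther than that from $z$.
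\end{proof}

\subsection{Finitely many orbits}

\begin{prop}\label{Finite}
There are finitely many $G$-orbits of tops.
\end{prop}

\begin{proof}
Let $A$ be a top and $t\in G_A\smallsetminus K_A$. We first show that the slopes of $t$ at the two ends are on the same side of $1$. If not, we can assume that $t$ moves points to the right near both ends. Let $C\sub A$ be a compact interval containing the fixed points of $t$ in $A$. By \eqref{Expand}, some $u\in K_A$ has an orbital $B\supseteq C\cup Ct$. The group generated by the conjugates $t^{-i}ut^i$, $0\le i\le n$, has an orbital $O_n$ containing $B,Bt,\dots,Bt^n$. There is an $i_0$ such that for $i>i_0$ the support of $t^{-i}ut^i$ in $A$ is bounded away from $(\inf A,\inf B]$. So a conjugate with $i\le i_0$ is non-trivial near the left end of $O_n$. For large $n$ it is trivial near the right end, which contradicts (U).

Take $t$ with both slopes less than $1$. A geodesic from $1$ to $t^n$ in $\Gamma(A^-)$ lies within $\Delta$ of the periodic path through the powers of $t$. So the intervals $Az$, for $z$ on the geodesic, come from a finite set independent of $n$. Also both heights exceed $\Delta$ at all but boundedly many of its vertices. For large $n$ we get a segment from $z_0$ to $z_1$ on which both heights exceed $\Delta$, with $Az_0=Az_1$, and with both heights larger at $z_1$ than at $z_0$. By Lemma \ref{Height}(c), neither height ever drops by $\Delta$ along this segment.

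For $z$ on the segment, read the label from $z$ to $z_1$ and then the label from $z_0$ to $z$. This gives $t_z\in G_{Az}$. By Lemma \ref{Height}(a), $t_z$ is an affine contraction on each of the two dyadic intervals of depth $2\Delta+D$ at the ends of $Az$.

Suppose that $Az\ne Az'$ determine the same two dyadic intervals. The images of $Az\cap Az'$ under the powers of $t_z$ exhaust $Az$, so $Az\cap Az'$ meets $\Lambda_{Az}$. It meets $\Lambda_{Az'}$ for the same reason. By Proposition \ref{Tops}(b) we may assume $Az\prec Az'$. Then $t_z$ fixes the two distinct left ends, which an affine contraction cannot do.

So the image of our segment in $\Gamma(A^+)$ is a closed path on a number of vertices bounded independently of $A$. It does not lift to a closed path in $\Gamma(A^-)$, so some simple cycle in it does not. Thus the ends of a translate of $A$ are ends of orbitals of an element of bounded length.
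\end{proof}

Fix a representative of each orbit of tops. A \emph{root} of $A$ is an element $\rho$ for which $A\rho$ is a representative. The roots of $A$ form a coset of $G_A$. If $A$ is ahead of $\lambda$, they give a single vertex $\rho(A)$ of $\Gamma(\lambda)$. In $\Gamma(A^-)$ they form an orbit of the deck group, called the \emph{axis}. Consecutive points of an axis are a bounded distance apart, and their heights form a non-constant arithmetic progression.

\begin{lemma}\label{Axis}
After $\Delta$ is enlarged, the following hold.
\begin{enumerate}
\item[(a)] In every $\Gamma(\lambda)$, every vertex of a geodesic is within $\Delta$ of every path with the same ends.
\item[(b)] If $h\in G_A\smallsetminus K_A$, every path from a vertex $z$ to $hz$ in $\Gamma(A^-)$ comes within $\Delta$ of the axis.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It remains to treat finitely many graphs $\Gamma(A^+)$. The vertices form the orbit of the rational number $\inf A$. Use as height the length of the preperiod of the binary expansion. Only finitely many vertices lie below a given height, and above height $D$ this function changes along edges exactly as $e$ does. So Lemma \ref{Height}(b) holds for it, and (c) and (d) follow as before.

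(b) The translates of the path by the powers of $h$ form a two-way infinite path at finite distance from the axis. By (a), the middle of a geodesic between two remote points of the axis is uniformly close to both. Now translate by a power of $h$.
\end{proof}

By (a), the graphs $\Gamma(\lambda)$ are uniformly hyperbolic and their connected subsets are uniformly quasiconvex.

\subsection{Two finiteness lemmas}

\begin{lemma}\label{Change}
For each $r$ there is a finite $Y_r\sub I$ with the following property. Let $C\prec A$ be tops with left ends $c$ and $a$. Let $\gamma$ be a geodesic in $\Gamma(C^+)$ from $\rho(C)$ to a vertex whose image in $\Gamma(A^+)$ is within $r$ of $\rho(A)$. If $z\in G$ represents a vertex within $r$ of $\gamma$, then $[az,cz]$ meets $Y_r$.
\end{lemma}

\begin{proof}
Take $m$ large in terms of $r$. Let $Y_r$ consist of the multiples of $2^{-m}$ and the left ends of the images of the representative tops under words of length at most $m$. Suppose that $[az,cz]$ misses $Y_r$. Then it is interior to a dyadic interval of depth $m$, and $z$ is farther than $m$ from the axis in both $\Gamma(A^-)$ and $\Gamma(C^-)$.

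In neither graph can $z$ be joined to the axis by a path with $e\ge e(z)-\Delta-2rD$. Indeed, we could continue such a path along the axis to a point of height about $e(z)$ and apply Lemma \ref{Height}(b).

Lift $\gamma$ to a geodesic in $\Gamma(C^-)$ that passes within $r$ of $z$. It starts on the axis, so the direction supplied by Lemma \ref{Height}(c) is the forward one. This gives a path from $z$, with $e\ge e(z)-\Delta-2rD$, whose image in $\Gamma(A^-)$ ends on the axis. By Lemma \ref{Height}(a), the labels of its initial segments are affine near $[az,cz]$. So the image has the same changes in height, a contradiction.
\end{proof}

\begin{lemma}\label{Stop}
There is no infinite sequence of tops $P_0\succ P_1\succ\cdots$ with finitely generated groups $H_0\ge H_1\ge\cdots$ such that $H_j\le G_{P_j}$ and $H_j\not\le K_{P_j}$.
\end{lemma}

\begin{proof}
Suppose there is one. By Lemma \ref{Axis}(b), each $P_j$ with $j\ge i$ has a root in a fixed bounded neighborhood of $H_i$ in the Cayley graph of $G$. So these tops lie in finitely many $H_i$-orbits. After passing to a subsequence, we have $P_{j+1}=P_jh_j$ with $h_j\in H_{j-1}$ for $j\ge1$. Let $E_1$ be finitely generated with orbital $P_1$, and put $E_{j+1}=h_j^{-1}E_jh_j$. The groups $\widehat H_j=\langle H_{j-1},E_j\rangle$ decrease. Let $Q_j\ne1$ be the restriction of $\widehat H_j$ to $P_{j-1}$.

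The finitely generated group $\widehat H_{j+2}\le K_{P_j}$ is trivial on an interval $V$ at the left end of $P_j$. Some $g\in E_j$ has $P_{j+1}g^n\sub V$ for all $n\ge1$: take a power of a suitable conjugate of an element that contracts toward that end. For $h\in\widehat H_{j+2}$, the commutator $hg^nh^{-1}g^{-n}$ agrees with $h$ on $P_{j+1}$.

Now let a finitely generated $K\le G$ map onto $Q_j$. Lift $g$ and finitely many generators $h$ to $K$, and form these commutators with $n=(m+1)!$. They generate a group that maps onto $Q_{j+2}$ and lies in $[K,K]$ and in every normal subgroup of index at most $m+1$. Iterating contradicts (W).
\end{proof}

\subsection{Remarks}

The use of (U) to couple the two ends of an orbital follows Bleak \cite{Bleak}, and the word ``focal'' is borrowed from \cite{BMRT}. That orbit graphs of finitely generated subgroups of Thompson's groups are quasi-isometric to trees is \cite[Theorem A]{HSZ}; see also \cite{BDPR}. The underlying idea goes back to Muller and Schupp \cite{MS}. We gave a proof because we need heights and uniform constants.

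\section{From large class to large arrays}\label{ArraySec}

\subsection{A tree that bounds the class}

\begin{lemma}\label{Cells}
Let $E\le G$ be finitely generated and preserve a closed set $C\sub I$. Suppose that the restriction of $H$ to $\Lambda(H,O)$ has class at most $\beta$ whenever $H\le E$ is finitely generated, $O$ is focal for $H$, and $\Lambda(H,O)\sub C$. Then $E|_C$ has class at most $\beta+\omega^2$.
\end{lemma}

\begin{proof}
Call an open interval $J$ a \emph{block} if its $E$-translates are pairwise equal or disjoint. Let $E_J$ be its stabilizer. In the Schreier graph of the orbit of $J$, all but finitely many edges give affine maps, and two paths of affine edges with the same ends give the same map. So $E_J|_J$ is finitely generated. It is trivial unless a translate of $J$ contains a breakpoint of a generator.

Define \emph{cells} recursively. The orbitals of $E$ are cells. Given a cell $O$, choose a minimal set $\Lambda$ of $E_O$ in $O$, equivariantly in $O$. For each gap $J$ of $\Lambda$, the orbitals of $E_J$ in $J$ are cells. All cells and gaps are blocks. Each cell has only finitely many $E_O$-orbits of gaps with $E_J|_J\ne1$.

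We claim that chains of cells have bounded length. Some $h\in E$ fixes the left end $p$ of a cell $O$ and expands to its right. Apply the letters of a high power of $h$ to a small dyadic interval containing a right neighborhood of $p$, and stop when its depth falls below the analogue of $D$ for $E$. This shows that one interval $U_O$ from a fixed finite list is carried by elements of $E$ onto arbitrarily small such dyadic intervals. Let $O\supset O'\supset O''$ be distinct cells. The left end of $O''$ is interior to $O'$. If $U_O=U_{O''}$, an element of $E$ carries a point of the minimal set of $O$ into $O'$. It preserves the block $O$, which is absurd. The claim follows.

Let a cell $O$ meet $C$. Either $E_O|_\Lambda$ is cyclic, or $\Lambda\sub C$ is perfect and $E_O|_\Lambda$ has class at most $\beta$. The pointwise stabilizer of $\Lambda$ acts on $C\cap O$ as a subgroup of the direct sum of the groups $E_J|_{C\cap J}$. A direct sum of groups of class at most $\gamma$ has class at most $\gamma+\omega+1$. So each layer of cells adds less than $\omega+\omega$ to the class, and the lemma follows.
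\end{proof}

Let $\mathcal T$ be the tree of finite sequences $(H_1,O_1),\dots,(H_n,O_n)$, ordered by extension, in which $H_i\le G$ is finitely generated, $O_i$ is focal for $H_i$, and
\[
H_{i+1}\le H_i\cap K_{O_i},\qquad \Lambda(H_{i+1},O_{i+1})\sub\Lambda(H_i,O_i).
\]
Call a tree \emph{large} unless it is well founded with rank less than $\ez$.

\begin{prop}\label{Large}
If $G$ has class at least $\ez$, then $\mathcal T$ is large.
\end{prop}

\begin{proof}
Suppose that $\mathcal T$ is well founded. Let a node of rank $\alpha$ end in $(H,O)$, and put $\Lambda=\Lambda(H,O)$. We claim that $H|_\Lambda$ has class at most $\omega^3(\alpha+1)$. By induction and Lemma \ref{Cells}, $E|_\Lambda$ has class at most $\omega^3\alpha+\omega^2$ for each finitely generated $E\le H\cap K_O$. A direct union and a cyclic extension give the claim. Now Lemma \ref{Cells} bounds the class of $G$ by $\omega^3\alpha+\omega^2$, where $\alpha$ is the rank of the empty node.
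\end{proof}

For a node $\tau$ ending in $(H,O)$, put $H_\tau=H$, and let $A_\tau$ be a top given for $O$ by Proposition \ref{Tops}(a). Then $H_\tau\le G_{A_\tau}$ and $H_\tau\not\le K_{A_\tau}$. If $\tau<\tau'$, then $H_{\tau'}\le K_{A_\tau}$, and the two tops are comparable by Proposition \ref{Tops}(b). Hence $A_{\tau'}\prec A_\tau$.

\subsection{A partition lemma}

The ordinal $\ez$ enters through the next lemma. It is the Erd\H os--Rado tree argument with ordinal bounds, in the manner of \cite{KS,KM}.

\begin{lemma}\label{Ramsey}
Fix $n$. In a large tree, let each chain $\tau_0<\dots<\tau_n$ have a color from a finite set that depends only on $\tau_0$. Then there are arbitrarily long chains in which the color of such a subchain depends only on its first term.
\end{lemma}

\begin{proof}
We induct on $n$, the case $n=0$ being trivial. Let $\mathcal U$ be the tree of finite chains in which the color of a subchain does not depend on its last term. We claim that $\mathcal U$ is large. Suppose instead that it has rank $\alpha<\ez$.

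Insert the nodes along a branch of the original tree, one at a time, into a finite subtree of $\mathcal U$. To insert $\tau$, start at the empty chain. At a chain $u$, look for a child already present whose last term gives the same colors as $\tau$ does when appended to the $n$-term subchains of $u$. Move to that child if it exists. Otherwise adjoin $u$ followed by $\tau$ as a new child. The number of children of $u$ never exceeds the finite number $c(u)$ of possible color patterns. The natural sum of the ordinals
\[
\omega^{\operatorname{rank}u}\cdot\bigl(c(u)-\text{number of children of }u\bigr)
\]
starts at $\omega^\alpha$ and drops with each insertion. So the original tree has rank at most $\omega^\alpha<\ez$, a contradiction.

Given $u_0<\dots<u_{n-1}$ in $\mathcal U$, each with at least two terms, list their penultimate terms and then the last term of $u_{n-1}$. Use the color of this list. The induction hypothesis gives long chains in $\mathcal U$, and their penultimate terms form the chains we want.
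\end{proof}

\subsection{Arrays}

Let $C\succ C'$ be tops with $C'=Ch$. The top of $h$ above $C$ is strictly above $C$ and does not depend on the choice of $h$. Call it the \emph{splitter} of $C$ and $C'$.

\begin{defn}
An \emph{array} is a family of tops $T(l,i)$, for $l\ge0$, $i\ge1$ and $l+i\le n$, such that consecutive entries $T(l,i)\succ T(l,i+1)$ of row $l$ lie in one $G$-orbit and have splitter $T(l+1,i)$.
\end{defn}

The entries form a chain, since all are above or equal to $T(0,n)$. Write $T'$ for the entry after $T$ in its row, and choose a geodesic $\sigma(T)$ from $\rho(T)$ to $\rho(T')$ in $\Gamma(T^+)$. The roots of the entries ahead of $\lambda$ are the \emph{special} vertices of $\Gamma(\lambda)$. Special vertices project to special vertices.

\begin{prop}\label{Arrays}
If $G$ has class at least $\ez$, then for every $k$ there is an array with an entry $T$ in row $k$ such that some vertex of $\sigma(T)$ is at distance at least $k$ from every special vertex of $\Gamma(T^+)$.
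\end{prop}

\begin{proof}
For chains of non-empty nodes of $\mathcal T$, put $T[\tau]=A_\tau$, and let $T[\tau_0,\dots,\tau_l]$ be the splitter of $T[\tau_0,\dots,\tau_{l-1}]$ and $T[\tau_1,\dots,\tau_l]$ when that is defined.

Let $\tau<\tau_0$, and let $H_\tau$ have generators of length at most $r$. Neighborhoods of $H_\tau$ of radius at least $r$ are connected in the Cayley graph of $G$. By Lemma \ref{Axis}(b) and induction, $T[\tau_0,\dots,\tau_l]$ has a root within $r+(l+1)\Delta$ of $H_\tau$. So it lies in one of finitely many $H_\tau$-orbits. Color $\tau<\tau_0<\dots<\tau_k$ by recording this orbit, or the symbol ``undefined,'' for each $l\le k$.

Take a long chain $\tau_0<\tau_1<\cdots$ from Lemma \ref{Ramsey}, and put $T(l,i)=T[\tau_{2i},\tau_{2i+2},\dots,\tau_{2i+2l}]$ for $l\le k$ and $i\le N+k+1-l$. Induction on $l$ shows that these are defined, that the $T(l,j)$ with $j>i$ lie in one $H_{\tau_{2i+1}}$-orbit, and that
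\[
T(l,i+1)\preceq A_{\tau_{2i+1}}\prec A_{\tau_{2i}}\preceq T(l,i).
\]
The first relation holds because the element that defines the splitter can be taken in $H_{\tau_{2i+1}}$.

Let $\rho$ be a root of $T(k,N)$. For each $i<N$ it represents $\rho(T(k,i+1))$ in $\Gamma(T(k,i)^+)$. The tops $T(k,i)\rho$ are distinct. So for large $N$ one of them is not the image of a representative under any short word, and the corresponding $\sigma(T(k,i))$ is as long as we please. The array with row $0$ equal to $T(0,i),\dots,T(0,i+k+1)$ has at most $(k+2)^2$ entries, and the conclusion follows.
\end{proof}

\section{Ladders}\label{LadderSec}

\subsection{Trails and networks}

Fix an array, and let $A$ be the splitter of consecutive entries $C$ and $C'$. The ends of $\sigma(C)$ have the same image in $\Gamma(A^+)$ and different images in $\Gamma(A^-)$. By Lemma \ref{Axis}(b), an initial segment of $\sigma(C)$, followed by at most $\Delta$ more edges, leads to a vertex over $\rho(A)\in\Gamma(A^+)$. Fix such a path in $\Gamma(C^+)$ and call it the \emph{trail} of $A$. Lemma \ref{Change} gives:
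\begin{equation}\label{Trail}
\text{if $z$ is within $r$ of the trail of $A$, then $[(\inf A)z,(\inf C)z]$ meets $Y_{r+\Delta}$.}
\end{equation}
In $\Gamma(A^+)$ we have $\rho(C)=\rho(C')$. So the images of the trails of $A$ and $A'$ together form a path between the ends of $\sigma(A)$, and $\sigma(A)$ lies within $\Delta$ of it.

The \emph{network} $N_l(\lambda)\sub\Gamma(\lambda)$ is the union of the images of $\sigma(C)$ and of the trail along it, over the entries $C$ that are ahead of $\lambda$, lie in rows $\ge l$, and are not last in their rows. It is connected. It grows as $l$ decreases, and the network at a later level projects into the network at an earlier one. It lies within $2\Delta$ of the images of the trails of the entries ahead of $\lambda$ in rows $\ge l$, provided $l\ge1$.

A set is \emph{$r$-connected} if any two of its points are joined within it by steps of length at most $r$. Fix $r_0\ge1$ so that, for each connected $N\sub\Gamma(\lambda)$, the complex of subsets of $N$ of diameter at most $r_0$ is simply connected. This is possible by the usual argument for Rips complexes \cite[III.$\Gamma$.3]{BH}, which applies to uniformly quasiconvex sets. Put
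\[
\Delta_1=\Delta+r_0,\qquad r_1=2\Delta+r_0,\qquad R_1=r_1+\Delta_1.
\]
A further constant $M$ will be fixed in Section \ref{CountSec}. It is important that $R_1$ does not depend on $M$.

\begin{defn}
A top $B$ is an \emph{$l$-ladder} of the array if $N_l(B^-)$ has two vertices that are at least $M$ apart and are within $\Delta_1$ of the axis.
\end{defn}

If such a $B$ is ahead of $\lambda$, then $\rho(B)$ is within $\Delta_1$ of $N_l(\lambda)$.

\subsection{Ladders are dense}

\begin{lemma}\label{Small}
There is a $d$, depending only on $G$ and $M$, with the following property. Let $z\in\Gamma(\lambda)$, and suppose that no $l$-ladder ahead of $\lambda$ has its root within $R_1$ of $z$. Let $Q$ be ahead of $\lambda$, and let $Z\sub N_l(Q^+)$ be $r_0$-connected, with image within $r_1$ of $z$. Then $Z$ has diameter at most $d$.
\end{lemma}

\begin{proof}
Each $w\in Z$ is the image of a vertex within $\Delta$ of some $\sigma(T)$ with $T\preceq Q$. Lift $\sigma(T)$ to a geodesic starting at the root in $\Gamma(T'^+)$ and apply Lemma \ref{Change}. It follows that $Qw$ contains a right neighborhood of a point of $Y_\Delta$. Color $w$ with such a point. If $w$ and $w'$ have the same color, then $Q$ meets $Qw'w^{-1}$.

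Choose a tree on $Z$ with edges of length at most $r_0$. Choose representatives in $G$ so that adjacent ones differ by words of length at most $r_0$. After a translation, one representative is $1$. We define levels $\lambda_0=\lambda,\lambda_1,\dots$. Call two representatives \emph{$j$-equivalent} if they have the same color and the same image in $\Gamma(\lambda_j)$. Let $H_j\le K(\lambda_j)$ be generated by the quotients $w'w^{-1}$ of $j$-equivalent pairs. If $H_j\le G_Q$, we stop, and then each class is a single point of $Z$. Otherwise let $B_j\succ Q$ be the top of $H_j$ above $Q$. It is ahead of $\lambda_j$, and we put $\lambda_{j+1}=B_j^-$.

By Lemma \ref{Axis}(b), the image of $Z$ in $\Gamma(B_j^-)$ comes within $\Delta_1$ of the axis. So $\rho(B_j)$ is within $R_1$ of $z$, and $B_j$ is not an $l$-ladder. The part of the image within $\Delta_1$ of the axis therefore has diameter less than $M$. The rest has boundedly many $r_0$-components. By Lemma \ref{Axis}(b), none of them contains two points of one orbit of the deck group. So each $j$-class splits into a bounded number of $(j+1)$-classes.

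The number of $j$-classes is thus bounded in terms of $j$. The group $H_j$ is the image of the fundamental group of the tree with $j$-equivalent vertices identified, so it is generated by words of length bounded in terms of $j$. Hence for each $j$ there are finitely many possible pairs $(H_j,B_j)$, over all instances of the lemma. Lemma \ref{Stop} and K\"onig's lemma bound the number of steps, and so they bound the size of $Z$.
\end{proof}

\begin{prop}\label{Dense}
There is an $n_0$, depending only on $G$ and $M$, with the following property. Let $\lambda=P^\pm$, and let $z\in N_{l+n_0}(\lambda)$ be at distance at least $n_0$ from every special vertex. Then some $l$-ladder $B\prec P$ has its root within $R_1$ of $z$.
\end{prop}

\begin{proof}
The vertex $z$ is the image of a vertex within $\Delta$ of some $z'\in\sigma(T_0)$, where $T_0$ is in a row $\ge l+n_0$. If $T_0\prec P$, we may assume $\lambda=P^-$. If $T_0=P$, then $\rho(P)$ is special and is far from $z$. So it suffices to find a ladder ahead of $\lambda$. Suppose there is none.

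For a function $f$ from a network to $\Z/2$, let $\partial f$ be the set of vertices that are within $r_0$ of a vertex with the other value. We construct entries $T_0,T_1,\dots,T_{n_0}$ in successively lower rows, and functions $f_j$ on $N_l(T_j^+)$ that separate the ends of $\sigma(T_j)$. By Lemma \ref{Axis}(a), the ball of radius $\Delta$ about $z'$ separates the ends of $\sigma(T_0)$ in $\Gamma(T_0^+)$. Let $f_0$ be the indicator of the complementary component containing one end. The image of $\partial f_0$ is within $r_1$ of $z$.

Given $f_j$, there is an $A_j\in\{T_j,T_j'\}$ such that $f_j$ separates the ends of the image of the trail of $A_j$. That trail runs along $\sigma(T_{j+1})$ for an entry $T_{j+1}$ in the next lower row. Pull $f_j$ back to a function $f$ on $N_l(T_{j+1}^+)$. In the Rips complex, the part of the coboundary of $f$ on each $r_0$-component of $\partial f$ is a cocycle, hence a coboundary. So some function $f_{j+1}$ separates the ends of the trail and has one of these components as $\partial f_{j+1}$.

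The set $\partial f_{j+1}$ meets the trail and projects into $\partial f_j$. By Lemma \ref{Small} it has diameter at most $d$. It is at distance at least $n_0-r_1$ from the terminal vertex of the trail, since that vertex lies over a special vertex. If $n_0$ is large, it therefore misses both the last $\Delta$ edges of the trail and the part of the geodesic $\sigma(T_{j+1})$ beyond the trail. So $f_{j+1}$ separates the ends of $\sigma(T_{j+1})$.

Let $w\in G$ represent a vertex of $\partial f_{n_0}$. It is within $d$ of the trail of every $A_j$. By \eqref{Trail}, each of the $n_0$ intervals $[(\inf A_j)w,(\inf T_{j+1})w]$ meets $Y_{d+\Delta}$. They have non-empty disjoint interiors, because $A_j\succ T_{j+1}\succeq A_{j+1}$. This is impossible if $n_0>2|Y_{d+\Delta}|$.
\end{proof}

\section{Counting components}\label{CountSec}

\subsection{Marks and links}

A \emph{rooted top} is a pair $(B,\rho)$ with $\rho$ a root of $B$. The group $G$ acts on these by translation, $h(B,\rho)=(Bh^{-1},h\rho)$, freely and with finitely many orbits. A \emph{mark} at $\lambda$ is a $K(\lambda)$-orbit of rooted tops ahead of $\lambda$. It is located at the vertex $\rho(B)$ of $\Gamma(\lambda)$, and distances between marks are distances between their locations.

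We now fix the remaining constants, in this order.
\begin{itemize}
\item $R_2=R_1+\Delta+\Delta_1$ and $R=2R_2+1$.
\item $L\ge4R$ is such that a geodesic in any $\Gamma(P^-)$ with ends within $R$ of the axis stays within $L-R$ of the axis.
\item $L'\ge L$ is such that, in any $\Gamma(\lambda)$, nearest points of an $L$-connected set to two vertices at most $R$ apart are at most $L'$ apart. This is the coarse Lipschitz property of projection to a quasiconvex set.
\item $M=2R(\nu+2)$, where $\nu$ bounds the number of marks within $L$ of a vertex.
\end{itemize}

A \emph{link} joins rooted tops $(B,\rho)$ and $(B',\rho')$ when the word length of $\rho^{-1}\rho'$, called the length of the link, is at most $L'$. The $K(\lambda)$-orbits of links make the marks at $\lambda$ into a graph, possibly with loops and multiple edges. Let $\kappa$ bound its valence.

\begin{defn}
A link of length at most $R$, with both ends ahead of $\lambda$, is \emph{$k$-witnessed at $\lambda$} if there is an array such that the marks of both ends contain $k$-ladders and are at distance at least $k$ from every special vertex of $\Gamma(\lambda)$.
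\end{defn}

This condition is invariant under translation and gets stronger as $k$ grows.

To pass to the limit in $k$ we complete the set of levels. The levels that a given top is ahead of form a chain, and two such chains meet in an initial segment. A \emph{moment} of such a chain is an ultrafilter on the Boolean algebra generated by its initial segments. We identify moments of two chains that agree on, and contain, the common segment. The moments of a chain form a compact linearly ordered space, in which the levels are the principal ultrafilters. Each moment has a base of convex sets of levels.

For a moment $\mm$, let $K(\mm)$ consist of the elements that lie in $K(\lambda)$ for $\mm$-almost all $\lambda$. Define ``ahead of $\mm$'' in the same way. We then have $\Gamma(\mm)$ and a graph of marks at $\mm$. Any bounded part of these is the same at $\mm$ as at almost all $\lambda$.

The moments that are limits of levels at which a given link is $k$-witnessed, for every $k$, form a closed set. If it is non-empty, it has a last element. The link is \emph{alive} at that moment and at all earlier ones. Otherwise the link is never alive. The components of the graph of marks and live links at $\mm$ are the \emph{live components}.

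\subsection{A potential}

A \emph{state} is a finite set $X$ of marks at a moment $\mm$. A mark in $X$ is \emph{exposed} if it is within $L$ of a mark that is not in $X$ but is in the live component of a mark of $X$. A link between two exposed marks is \emph{spare}. Let $c(X)$ be the number of components of the graph on $X$ formed by the live links and the spare links. Put
\[
\Psi(X)=|X|-c(X)-\#\{\text{spare links}\}-\kappa\cdot\#\{\text{exposed marks}\}.
\]
Discarding a spare link raises $c$ by at most one. So declaring extra marks exposed cannot raise $\Psi$, and $\Psi(X)$ is at most the sum of the values of $\Psi$ on the $L$-components of $X$.

\begin{prop}\label{Start}
If $G$ has class at least $\ez$, then some state has $\Psi>0$.
\end{prop}

\begin{proof}
Apply Proposition \ref{Dense} at the vertex given by Proposition \ref{Arrays} to get a ladder $B$. Apply it again, at level $B^+$ near $\rho(B)$, to get a ladder $B'\prec B$ within $R$. There are finitely many orbits of links, and $k$ is arbitrary. So there is a link from some $x=(B,\rho)$ to a strictly lower top that is alive at $B^+$.

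Let $\mm$ be the earliest moment of the chain of $B$. If $y$ and $hy$ are both ahead of $\mm$, their tops lie below a common $Q\succeq B$. Then $h\in K(\mm)$ by Proposition \ref{Tops}(c). So there are finitely many marks at $\mm$. The live component $X$ of $x$ has no exposed marks, and $\Psi(X)=|X|-1$. We are done unless $|X|=1$.

In that case every link at $x$ that is ever alive joins $x$ to a translate $hx$. Consider the finitely many tops $P\succ B$ for which such a link is alive at $P^-$ and has $h\in G_P\smallsetminus K_P$. The link found above supplies one, so there is a highest one, $P$. By Proposition \ref{Tops}(c), every link at $x$ that is alive at $P^-$ has $h\in G_P$. So the live component of $x$ at $P^-$ is a Cayley graph of a non-trivial subgroup of the deck group. A set of $n$ consecutive marks in it has $\Psi=n-O(1)$.
\end{proof}

We will show that no state has $\Psi>0$. The next two lemmas describe what happens when a mark disappears and when a link dies.

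\subsection{Passing a mark}

\begin{lemma}\label{Wrap}
Let a link that is alive at $P^+$ join a rooted copy of $P$ to a rooted top $y$ below $P$. Then, at $P^-$, live links within $L$ of the axis join $y$ to two distinct marks in one orbit of the deck group.
\end{lemma}

\begin{proof}
For each large $k$ there is an array in which $P$ and the top of $y$ are $k$-ladders, and in which the special vertices of $\Gamma(P^-)$ are at distance at least $k$ from the axis. Some vertex of $N_k(P^-)$ within $\Delta_1$ of the axis is at distance at least $M/2$ from $y$. Take the first $M/2$ edges of a geodesic from $y$ to it. They lie within $L-R$ of the axis, and within $\Delta+\Delta_1$ of $N_k(P^-)$. By Proposition \ref{Dense}, each of their vertices is within $R_2$ of a $(k-n_0)$-ladder.

This gives a path of links from $y$, witnessed at $P^-$ with a parameter that tends to infinity with $k$. It stays within $L$ of the axis and visits more than $\nu$ marks, so two of them lie in one orbit of the deck group. There are finitely many possible paths, and one occurs for infinitely many $k$.
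\end{proof}

\subsection{Dying links can be bypassed}

Let $X$ be an $L$-connected state at $\mm$. Choose rooted tops representing its marks by lifting a spanning tree of links. Let $H(X)\le K(\mm)$ be generated by the finitely many $h\in K(\mm)$ for which a link joins a representative to the $h$-translate of a representative. If $\mm=P^+$, the mark of $P$ is called \emph{due}. No other mark is due.

\begin{lemma}\label{Bypass}
Let $f:X\to\Z/2$ be constant across the spare links and across the links that are alive at some moment later than $\mm$. If a live link joins marks $u,v\in X$ that are not due, then $f(u)=f(v)$.
\end{lemma}

\begin{proof}
We may assume that $\mm$ is the last moment at which this link is alive. Choose a convex set $U\in\mm$ of levels, a singleton if $\mm$ is a level, with the following properties.
\begin{enumerate}
\item[(i)] For $\lambda\in U$ we have $H(X)\le K(\lambda)$, and the $4L$-neighborhood of $X$, with its marks and links, is the same at $\lambda$ as at $\mm$.
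\item[(ii)] If $B$ is the top that represents $u$ or $v$, then $B^+$ is later than all of $U$.
\item[(iii)] If $\mm$ is not a level, then for each representative $(B,\rho)$, the points $(\inf P)\rho$, for the tops $P$ with a level in $U$, lie in one component of $I\smallsetminus Y_{R_1+\Delta}$.
\end{enumerate}
By compactness there is a $k_0$ with two further properties.
\begin{enumerate}
\item[(iv)] A link in that neighborhood that is $k_0$-witnessed at a level in $U$ is alive at $\mm$.
\item[(v)] A link starting at a representative that is $k_0$-witnessed at a level later than all of $U$ is alive after $\mm$.
\end{enumerate}
Take $k$ much larger than $k_0+n_0+L+\operatorname{diam}X$, and take an array that $k$-witnesses our link at some $\lambda\in U$. At $\lambda$ and at all later levels, the special vertices are far from everything that lies over the $4L$-neighborhood of $X$. So Proposition \ref{Dense} applies there. Every ladder that we use is a $(k-1-3n_0)$-ladder, and any two that lie there and are at most $R$ apart are joined by a $k_0$-witnessed link.

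For a mark or vertex $y$ at $\lambda$, let $\pi(y)$ be a nearest mark of $X$, with $\pi(y)=y$ for $y\in X$. Put $f^*(y)=f(\pi(y))$. Call $y$ \emph{admissible} if it is the mark of a $(k-1-n_0)$-ladder within $L+R_1$ of $X$, or a vertex of $N_{k-1}(\lambda)$ farther than $L$ from $X$.

\smallskip
\emph{Step 1. If $y$ and $y'$ are admissible, at most $R$ apart, and not both in $X$, then $f^*(y)=f^*(y')$.}

First, any $(k-1-2n_0)$-ladder within $L$ of $X$ is in the live component of $u$. Indeed, a geodesic from it to $u$ stays within $\Delta+\Delta_1$ of $N_{k-1-2n_0}(\lambda)$ and within $L+\Delta$ of $X$. Each vertex on it has a ladder within $R_2$, and (iv) applies.

Next, $\pi(y)$ is exposed if $y\notin X$. This is now clear if $y$ is within $L$ of $X$. Otherwise let $w$ lie on a geodesic from $y$ to $\pi(y)$, at distance $L-R_2$ from $\pi(y)$ and hence from $X$. There is a path from $y$ to $u$ within $\Delta_1$ of $N_{k-1-n_0}(\lambda)$, and a path from $u$ to $\pi(y)$ within $L/2$ of $X$. By Lemma \ref{Axis}(a), $w$ is within $\Delta$ of the first path. So there is a $(k-1-2n_0)$-ladder within $R_2$ of $w$. It is outside $X$ and within $L$ of $\pi(y)$, as required.

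If $y\notin X$ and $y'\in X$, then $y$ itself shows that $y'$ is exposed. So in all cases $\pi(y)$ and $\pi(y')$ are exposed. They are at most $L'$ apart, so they are equal or joined by a spare link.

\smallskip
Given a path in $N_{k-1}(\mu)$, with $\mu$ later than $\lambda$, form its \emph{shadow} as follows. Replace each vertex whose image is within $L$ of $X$ by a $(k-1-n_0)$-ladder within $R_1$ of it at level $\mu$. Keep the other vertices. The terms of the shadow have admissible images at $\lambda$, and consecutive terms are at most $R$ apart.

\smallskip
\emph{Step 2. The function $f^*$ takes one value $b$ on the shadows of the trails of all entries $A$ ahead of $\lambda$ in rows $\ge k$.}

The trail of $A$ lies at a level $C^+$ later than $A^+$. By Step 1 we need only consider consecutive terms that both lie over $X$. They are joined by a link that is $k_0$-witnessed at $C^+$. Translate by an element of $K(\lambda)$ so that the link starts at a representative. The translate of $C^+$ is later than all of $U$. This is clear if $U=\{\lambda\}$, and otherwise it follows from \eqref{Trail} and (iii). By (v), $f$ is constant across the link. So $f^*$ is constant on each shadow. The images of these trails are connected to one another through their ends, which are special vertices, so the constants agree.

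\smallskip
\emph{Step 3. We have $f(u)=b$.}

Translating the array by an element of $K(\lambda)$ changes nothing at $\lambda$. So we may assume that the top $B$ representing $u$ is a $k$-ladder. Take a path in $N_k(B^+)$ from within $\Delta_1$ of $\rho(B)$ to a special vertex. Form its shadow, and put $B$ in front. Let $y$ be the first term that does not lie over $X$.

The terms before $y$ form a path of links that are $k_0$-witnessed at $B^+$. Lift it to a path of rooted tops starting at the representative of $u$. Each of these rooted tops is an $H(X)$-translate of a representative, and $H(X)$ fixes every level in $U$. By (ii) and (v), $f$ is constant along this path. Step 1 now gives $f^*(y)=f(u)$. The image of $y$ is within $R_1$ of $N_k(\lambda)$, so it is within $2R_1+2\Delta\le R$ of a term of one of the shadows in Step 2. By Step 1 again, $f^*(y)=b$.

\smallskip
The same argument gives $f(v)=b$.
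\end{proof}

\subsection{The tower}

The last step passes repeatedly to finite pieces of infinite cyclic covers, as in the tower arguments of \cite{Howie}.

\begin{prop}\label{None}
No state has $\Psi>0$.
\end{prop}

\begin{proof}
Suppose that a state $X$ at $\mm$ has $\Psi(X)>0$. We may take $X$ to be $L$-connected. We construct a new such state at a later moment.

Put $H=H(X)$. Let $\Omega$ be the chain of levels $\lambda$ such that all the representatives are ahead of $\lambda$ and $H\le K(\lambda)$. At each moment of $\Omega$ after $\mm$ there is a copy of $X$ with the same links. It has no new exposed marks, since live components project into live components. Move to the last moment of $\Omega$ at which all the live links of $X$ are still alive. This does not lower $\Psi$, and we rename that moment $\mm$. Now either a live link is not alive after $\mm$, or $\mm$ is the last moment of $\Omega$.

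By Lemma \ref{Bypass}, $c(X)$ is unchanged if we stop counting as live those links that die at $\mm$ and have no due end.

\smallskip
\emph{Case 1. The moment $\mm$ is not of the form $P^+$.}

Say that a link \emph{persists} if both its ends are ahead of a common level later than $\mm$. Links alive after $\mm$ persist. Discard the links that do not persist. This does not lower the expression for $\Psi$, so some component $X'$ of what remains contributes a positive amount.

Lift a spanning tree of $X'$, and form generators $h$ from the persisting links, as for $H(X)$. All the lifted links at these representatives are ahead of a common level later than $\mm$, say a level of the top $Q$. Each $h$ has $Qh\cap Q\ne\emptyset$. So either $h\in K_Q$, or $h$ has a top $P\succeq Q$. In the second case $P^+$ is later than $\mm$, because $h\in K(\mm)$ and $\mm\ne P^+$. Thus there is a moment later than $\mm$ at which $X'$ has a copy with all its persisting links, and at which its surviving live links are still alive. The copy has no new exposed marks, so it has $\Psi>0$. Pass to an $L$-component with $\Psi>0$.

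If all links persisted, this argument would extend $\Omega$ past $\mm$. So the new state has fewer links or fewer live links than $X$.

\smallskip
\emph{Case 2. We have $\mm=P^+$.}

Let $X^\circ$ be $X$ without its due mark $x_0$, if it has one. Give $X^\circ$ the links alive at $P^-$ and the spare links. Let $c_0$ count the components of this graph that lift homeomorphically to the infinite cyclic cover at $P^-$. Each of the other components has a preimage with finitely many components.

Let $X_n$ consist of $n$ consecutive deck translates of a set of lifts of the marks of $X^\circ$. Apart from $O(1)$ marks near its two ends, every exposed mark of $X_n$ lies over an exposed mark of $X$. Declare all the marks over exposed marks to be exposed. The resulting graph has $nc_0+O(1)$ components. Hence
\[
\Psi(X_n)\ \ge\ n\bigl(|X^\circ|-c_0-s-\kappa q\bigr)-O(1),
\]
where $s$ and $q$ count the spare links and exposed marks of $X$ that lie in $X^\circ$. We claim that the coefficient of $n$ is at least $\Psi(X)$.

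If there is no due mark, then $c_0\le c(X)$. If $x_0$ is exposed, then $c_0\le c(X)-1+\kappa$, and $q$ is one less than the number of exposed marks of $X$. Finally, suppose that $x_0$ is not exposed. It has no spare links, and the paths of Lemma \ref{Wrap} project into $X^\circ$. So none of the pieces left from the component of $x_0$ lifts homeomorphically, and $c_0\le c(X)-1$. The claim holds in each case.

For large $n$, some $L$-component of $X_n$ has $\Psi>0$, and it is the new state. If $H\le K_P$, it is a copy of part of $X$, with fewer marks or fewer live links.

\smallskip
We obtain an infinite sequence of states. Each step other than Case 2 with $H\not\le K_P$ lowers the total number of marks, links and live links. So Case 2 with $H\not\le K_P$ occurs infinitely often. At each step, after a deck translation if necessary, the new representatives can be chosen among the $H$-translates of the old ones. The groups $H(X)$ then decrease. This contradicts Lemma \ref{Stop}.
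\end{proof}

\section{The main theorem}\label{MainSec}

\subsection{The upper bound}

Propositions \ref{Start} and \ref{None} show that $G$ has class less than $\ez$. This proves Theorem \ref{Bound}.

Any elementary amenable subgroup of $F$ is the direct union of its finitely generated subgroups, so its class is at most $\ez+1$.

Let $\beta$ be a limit ordinal. An extension of two groups in $EG_\beta$ is in $EG_\beta$. A finitely generated direct limit of groups in $EG_\beta$ is a quotient of one of them. So no finitely generated group has class $\beta+1$. This proves that both conditions in Theorem \ref{Main} are necessary.

\subsection{Realizing the classes}

The subgroups $\Z$ and $\Z\wr\Z$ of $F$ have classes $0$ and $1$. The classes $\alpha+2$ with $\alpha<\ez$ are realized by finitely generated subgroups in \cite[Theorem 1]{BBM}.

There remain the ordinals $\beta+1$ with $\beta\le\ez$ a limit, and here we use Brin's direct sum construction \cite{BrinEA}. Choose subgroups of $F$ whose classes increase to $\beta$, and put copies of them in pairwise disjoint dyadic intervals. They generate their direct sum. This group is not in $EG_\beta$, and it is a direct union of groups in $EG_\beta$. So its class is $\beta+1$, and the proof of Theorem \ref{Main} is complete.

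\begin{thebibliography}{99}

\bibitem{Bleak} C.~Bleak, \emph{A geometric classification of some solvable groups of homeomorphisms}, J. Lond. Math. Soc. (2) \textbf{78} (2008), 352--372.

\bibitem{BBM} C.~Bleak, M.~G. Brin, and J.~T. Moore, \emph{Complexity among the finitely generated subgroups of Thompson's group}, J. Comb. Algebra \textbf{5} (2021), 1--58.

\bibitem{BDPR} C.~Bodart, D.~D'Angeli, D.~Perego, and E.~Rodaro, \emph{A graph-theoretical characterisation of subgroups of Thompson's group $V$}, arXiv:2608.02111.

\bibitem{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, Berlin, 1999.

\bibitem{BrinU} M.~G. Brin, \emph{The ubiquity of Thompson's group $F$ in groups of piecewise linear homeomorphisms of the unit interval}, J. London Math. Soc. (2) \textbf{60} (1999), 449--460.

\bibitem{BrinEA} M.~G. Brin, \emph{Elementary amenable subgroups of R.~Thompson's group $F$}, Internat. J. Algebra Comput. \textbf{15} (2005), 619--642.

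\bibitem{BMRT} J.~Brum, N.~Matte Bon, C.~Rivas, and M.~Triestino, \emph{Locally moving groups and laminar actions on the line}, arXiv:2104.14678.

\bibitem{CFP} J.~W. Cannon, W.~J. Floyd, and W.~R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. (2) \textbf{42} (1996), 215--256.

\bibitem{Chou} C.~Chou, \emph{Elementary amenable groups}, Illinois J. Math. \textbf{24} (1980), 396--407.

\bibitem{DNR} B.~Deroin, A.~Navas, and C.~Rivas, \emph{Groups, orders, and dynamics}, arXiv:1408.5805.

\bibitem{Howie} J.~Howie, \emph{On pairs of 2-complexes and systems of equations over groups}, J. Reine Angew. Math. \textbf{324} (1981), 165--174.

\bibitem{HSZ} J.~Hyde, R.~Skipper, and M.~C.~B. Zaremsky, \emph{Action graphs, semiconjugacy, and non-embedding in Thompson's group $V$}, arXiv:2605.20564.

\bibitem{KM} A.~Kanamori and K.~McAloon, \emph{On G\"odel incompleteness and finite combinatorics}, Ann. Pure Appl. Logic \textbf{33} (1987), 23--41.

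\bibitem{KS} J.~Ketonen and R.~Solovay, \emph{Rapidly growing Ramsey functions}, Ann. of Math. (2) \textbf{113} (1981), 267--314.

\bibitem{MS} D.~E. Muller and P.~E. Schupp, \emph{The theory of ends, pushdown automata, and second-order logic}, Theoret. Comput. Sci. \textbf{37} (1985), 51--75.

\bibitem{Navas} A.~Navas, \emph{Groups, orders, and laws}, Groups Geom. Dyn. \textbf{8} (2014), 863--882.

\bibitem{WW} P.~Wesolek and J.~Williams, \emph{Chain conditions, elementary amenable groups, and descriptive set theory}, Groups Geom. Dyn. \textbf{11} (2017), 649--684.

\end{thebibliography}

\end{document}
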